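\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Spec}{\mathrm{Spec}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

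\begin{document}

\title[Tame extensions ramified at one prime]{Nonsolvable tame extensions of $\Q$ ramified at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tame fundamental group of $\Spec\Z[1/p]$ is nonsolvable for all primes $p$ outside a set of density zero. More precisely, it has a quotient $\PSL_2(\F)$ or $\PGL_2(\F)$ with $\F$ a large finite field.
\end{abstract}

\maketitle

\section{Introduction}

Call a finite Galois extension of $\Q$ a \emph{$p$-field} if $p$ is the only finite prime that ramifies in it. Class field theory gives access to the solvable $p$-fields, but nonsolvable ones are harder to find. Serre \cite{Se1} obtained them for $p\ge 11$ from modular forms of level one. Gross \cite{Gr2} conjectured that they exist for the four remaining primes as well, and the work of Demb\'el\'e \cite{Dem}, Demb\'el\'e--Greenberg--Voight \cite{DGV} and Dieulefait \cite{Die} completed the proof of the following:

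\begin{theorem}\label{wild}
For every prime $p$ there is a nonsolvable $p$-field.
\end{theorem}

These fields are cut out by representations in characteristic $p$, and nothing in their construction prevents wild ramification. Much less is known about \emph{tame} $p$-fields, whose Galois groups are the finite quotients of the tame fundamental group of $\Spec\Z[1/p]$. Harbater \cite{Har} showed that this group is cyclic for $p<23$, so the tame analogue of Theorem \ref{wild} must allow exceptions. Jones and Roberts \cite{JR} tabulated $p$-fields with small Galois groups, and conjectured that every nontrivial group with cyclic abelianization occurs with positive frequency as $p$ varies.

To our knowledge, it was not known that nonsolvable tame $p$-fields exist for infinitely many $p$. Specialization of polynomials gives symmetric groups with one ramified prime under Schinzel's hypothesis (see \cite[Theorem 6.6]{BEF}), and with at most four unconditionally \cite{BS}. Weight one forms in positive characteristic give individual examples, beginning with Mestre's $\PSL_2(\F_8)$-extension ramified at $1429$; see \cite{Sch}. The infinite families of such forms in \cite{ALW} come from specialization, and their levels are not confined to powers of a prime.

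We prove the tame analogue of Theorem \ref{wild} for almost all $p$.

\begin{theorem}\label{main}
Fix $N\ge 4$. For all primes $p$ outside a set of density zero, there is a tame $p$-field with Galois group $\PSL_2(\F)$ or $\PGL_2(\F)$, for some finite field $\F$ with at least $N$ elements.
\end{theorem}

In particular, infinitely many of these groups are Galois groups of tame extensions of $\Q$ with a single ramified finite prime.

We look for a representation $\rho\colon G_\Q\to\GL_2(\bar\F_\ell)$ which is unramified outside $p$, and whose restriction to a decomposition group at $p$ is tame and irreducible, with projective inertia of order divisible by a given divisor $m$ of $p+1$. Such a $\rho$ has large image. The natural source for $\rho$ is a form of weight one which is supercuspidal at $p$. There are no such forms in characteristic zero when $m>5$, and the Riemann--Roch theorem over a field predicts none in characteristic $\ell$.

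We therefore treat all $\ell$ at once. The cohomology in weight one is a perfect complex over a ring $R$ of cyclotomic $S$-integers, and it has an Euler characteristic in $K_0(R)=\Z\oplus\Cl(R)$. The component in $\Z$ vanishes. If the component in the class group does not, there must be cohomology in some characteristic $\ell$. The proof has three steps:
\begin{enumerate}
\item We compute this ideal class (Proposition \ref{euler}). The forms in question are sections of a vector bundle $\cW$ attached to a Weil representation. Away from the cusp, $\cW\otimes\cW$ is the structure sheaf of the group scheme $E[p]\otimes\F_{p^2}$, even in characteristic $p$, and a fixed point formula applies to it.
\item We attach $\rho$ to a nonzero section in characteristic $\ell$ (Proposition \ref{galois}). The ideal class is supported above $p$, so we cannot invert $p$, and the case $\ell=p$ has to be included. There the section yields a supersingular form of level one.
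\item For almost all $p$, we find a divisor $m$ of $p+1$ and a character of $\Cl(R)$ which detects the class (Lemma \ref{characters}).
\end{enumerate}

Several ingredients have a history. Chinburg, Pappas and Taylor \cite{CPT} discovered that lattices of modular forms can have nontrivial Steinitz class, and computed it for weight two forms on $\Gamma_1(p)$ with a given character. Their theory concerns tame abelian covers, whereas supercuspidal forms come from the wild nonabelian cover $X(p)\to X(1)$. Over $\C$, the description of $\cW\otimes\cW$ is a classical property of the Weil representation \cite{Howe}. Its integral form is akin to the Stone--von Neumann theorem for theta group schemes \cite{MB}, though we prove it directly. The fixed point formula is a case of Thomason's \cite{Th}, and we include the short proof. Forcing a large image by means of a tame induced representation at one prime is a technique of Khare and Wintenberger \cite{KW}, applied to the inverse Galois problem in \cite{W1} and \cite{KLS}.

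The bundle $\cW$ is constructed in Section \ref{weil}. Sections \ref{ktheory} and \ref{reps} carry out steps (1) and (2). Section \ref{proof} contains step (3) and the proof of Theorem \ref{main}. Section \ref{example} gives an explicit family of primes to which the method applies.

\section{The Weil representation over the integers}\label{weil}

\subsection{A vector bundle on the moduli stack}

Let $\cX$ be the compactified moduli stack of elliptic curves over $\Z[1/6]$ (see \cite{DR}). It is the weighted projective line attached to the graded ring $\Z[1/6][E_4,E_6]$. Write $\omega$ for the Hodge bundle, $\infty$ for the cusp $\Delta=0$, and $\cY$ for its complement. The canonical bundle is $\omega^2(-\infty)$. Let $E\to\cX$ be the smooth locus of the universal Weierstrass curve, which is a smooth group scheme.

Fix a prime $p\ge5$. Put $\zeta=e^{2\pi i/p}$ and $R_0=\Z[1/6,\zeta]$. In this section $\cX$ is taken over $R_0$. Let $A=\F_{p^2}$, with conjugation $x\mapsto\bar x$, and put
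$$Q(x)=x\bar x,\qquad B(x,y)=x\bar y+\bar xy,\qquad C=\{c\in A: Q(c)=1\}.$$
Fix $\iota\in A$ with $Q(\iota)=-1$. For $n\in\F_p$, let $\langle n\rangle\in[0,1)$ be the fractional part of $n/p$.

Let $S$ and $T$ be the usual generators of $\SL_2(\Z)$. We consider tuples $h=(h_x)_{x\in A}$ of modular forms of weight $w$ on $\Gamma(p)$ such that
\begin{equation}\label{law}
h_x|T=\zeta^{Q(x)}h_x,\qquad h_x|S=-\frac1p\sum_{y\in A}\zeta^{-B(x,y)}h_y .
\end{equation}
These formulas define the Weil representation $W$ of $\SL_2(\F_p)$ attached to $(A,Q)$. The group $C$ acts by $(ch)_x=h_{cx}$. If $\theta$ is a character of $C$ with $\theta^2\ne1$, the $\theta$-eigenspace $W_\theta$ is irreducible and self-dual. The irreducible representations of $\GL_2(\F_p)$ containing it are the cuspidal representations attached to the characters $\Theta$ of $A^\times$ with $\Theta|_C=\theta^{\pm1}$ (see \cite[\S4.1]{Bump}).

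Let $M_w$ be the module of tuples satisfying \eqref{law} whose expansions in $q^{1/p}$ have coefficients in $R_0$, and let $M=\bigoplus_w M_w$. The forms on $\Gamma(p)$ with coefficients in $\Q(\zeta)$ have bounded denominators, and give a rational structure stable under $\SL_2(\F_p)$. So $M_w\otimes_{R_0}\C$ is the space of all tuples satisfying \eqref{law}.

\begin{lemma}\label{bundle}
The module $M$ is finitely generated over $R_0[E_4,E_6]$, and the associated sheaf $\cW$ on $\cX$ is a vector bundle of rank $p^2$. For each maximal ideal $\fl$ of $R_0$, the $q$-expansion map is injective on $M_w/\fl M_w$.
\end{lemma}

\begin{proof}
There is an $n$ such that, for all $h\in M_w$, all translates of $p^nh_x$ under $\SL_2(\F_p)$ have coefficients in $R_0$. Hence the forms $p^nh_x$ lie in the integral closure of $R_0[E_4,E_6]$ in a fixed finite extension of its fraction field. This gives finite generation.

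The last assertion holds because $M_w$ is saturated in $R_0[[q^{1/p}]]^A$. It implies that $M/\fl M$ is torsion-free over $(R_0/\fl)[E_4,E_6]$. Thus $\cW$ is flat over $R_0$ and torsion-free on each fibre of the smooth curve $\cX$, so it is locally free. Over $\C$ it is the flat bundle attached to $W$, extended across the cusp by the condition $h_x\in q^{\langle Q(x)\rangle}\C[[q]]$.
\end{proof}

\subsection{Its tensor square}

Let $H=E[p]\otimes_{\F_p}A$. This group scheme is finite and flat over $\cY$. On the Tate curve, denote the point $q^{1/p}\otimes a+\zeta\otimes b$ of $H$ by $(a,b)$. For $a,u\in A$, let $e_{a,u}$ be the function with value $\zeta^{B(u,b)}$ at $(a,b)$, and value $0$ at $(a',b)$ for $a'\ne a$.

Over $R_0((q))$ we have $H=\coprod_{a\in A} H_a$. If $a$ has coordinates $a_1,a_2$ in a basis of $A$, then $H_a$ is given by the equations $X_1^p=q^{a_1}$, $X_2^p=q^{a_2}$. Taking monomials in $X_1,X_2$, we see that the functions
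$$q^{\langle B(u,a)\rangle}e_{a,u}\qquad(a,u\in A)$$
form a basis of the coordinate ring of $H$ over $R_0((q))$. Their span over $R_0[[q]]$ is a subring. Gluing it to $H|_{\cY}$ gives a finite flat $\cX$-scheme $\bar H$ with an action of $C$. It contains $H$ as an open subscheme, and the complement consists of the fibres at $\infty$ of the pieces with $a\ne0$. We regard $\cO_{\bar H}$ as a vector bundle on $\cX$, on which $C$ acts by $(c\varphi)(P)=\varphi(cP)$.

\begin{prop}\label{square}
There is a $C$-equivariant injection $\Phi\colon\cW\otimes\cW\to\cO_{\bar H}$, given on the Tate curve by
\begin{equation}\label{Phi}
\Phi(h\otimes h')=\sum_{x,y\in A}h_x\,h'_{\iota y}\;e_{x-y,\,(x+y)/2}.
\end{equation}
Its cokernel is a vector bundle on $\infty$ with a basis indexed by a subset of $(A\setminus\{0\})^2$. The group $C$ and the automorphism $-1$ of the Tate curve permute this basis by scalar multiplication on the indices.
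\end{prop}

\begin{proof}
The value of the right side of \eqref{Phi} at $(a,b)$ is
$$\Phi_{a,b}=\sum_{u\in A}\zeta^{B(u,b)}\,h_{u+a/2}\,h'_{\iota(u-a/2)}.$$
Since $Q(u+a/2)-Q(u-a/2)=B(u,a)$, we have $\Phi_{a,b}|T=\Phi_{a,a+b}$. Also
$$\Phi_{a,b}|S=\frac1{p^2}\sum_{x,y}h_xh'_{\iota y}\sum_u\zeta^{B(u,b)-B(u+a/2,x)+B(u-a/2,y)}=\Phi_{b,-a}.$$
So $\Phi_{a,b}|\gamma=\Phi_{(a,b)\gamma}$ for all $\gamma\in\SL_2(\Z)$, which is the transformation law of a function on $H$. Thus \eqref{Phi} defines an equivariant map over $\C$. It is defined over $R_0$ by the $q$-expansion principle.

Let $\cO'\subset\cO_{\bar H}$ be the vector bundle which agrees with $\cO_{\bar H}$ on $\cY$, and which has the basis
$$q^{\langle Q(x)\rangle+\langle -Q(y)\rangle}e_{x-y,\,(x+y)/2}\qquad(x,y\in A)$$
at the cusp. The exponent here exceeds $\langle Q(x)-Q(y)\rangle$ by $0$ or $1$, and by $0$ if $xy=0$. So $\cO_{\bar H}/\cO'$ has the form stated in the proposition. The map $\Phi$ takes values in $\cO'$, and by Fourier inversion it is an isomorphism onto $\cO'$ in characteristic zero. As $\cX$ is regular, it remains to show that it is an isomorphism at the generic point of the fibre over each maximal ideal $\fl$.

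Let $\fo$ be the localization of $R_0((q))$ at the prime generated by $\fl$. It is a discrete valuation ring, and we may check our claim after the flat base change to $\fo$. Put $\Lambda=\bigoplus_{x}\fo\, q^{\langle Q(x)\rangle}$, and let $\Lambda'\subset\Lambda$ be the span of the $q$-expansions of elements of $M$. By \eqref{Phi} it suffices to prove that $\Lambda'=\Lambda$. Lemma \ref{bundle} shows that $\Lambda'\not\subset\fl\Lambda$.

A section of $\cO_H\otimes\omega^w$ over $\cY$ can be written as $\sum g_{xy}\,e_{x-y,(x+y)/2}$. The $g_{xy}$ are weakly holomorphic forms with coefficients in $R_0$, and they transform like the products $h_xh'_{\iota y}$. Since the pairing $\Phi_{0,0}=\sum_yh_yh'_{\iota y}$ is invariant, the matrix $(g_{xy})$ maps $M[1/\Delta]$ into itself. It therefore preserves $\Lambda'$. These sections generate $\cO_H$ over $\cY$ as $w$ varies, so the matrices $(g_{xy})$ span $\mathrm{End}_\fo(\Lambda)$. Hence $\Lambda'=\Lambda$.
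\end{proof}

\section{Some $K$-theory}\label{ktheory}

\subsection{Fixing notation}

Let $m>5$ be a divisor of $p+1$ which is prime to $6$. From now on $\cX$ and $\cW$ are taken over the Dedekind ring
$$R=\Z[1/6m,\zeta_{pm}].$$
Let $O=\Z[\zeta_m]$, choose a prime $\fp$ of $O$ above $p$, and identify $O/\fp$ with $A$. Then $\mu_m\subset O^\times$ becomes a subgroup of $C$. For $a\in(\Z/m\Z)^\times$, let $\sigma_a$ be the automorphism $\zeta_m\mapsto\zeta_m^a$ of $O$, and let $x_a\in\Cl(R)$ be the class of $\sigma_a(\fp)R$.

In $K_0(R)=\Z\oplus\Cl(R)$, the second summand is an ideal of square zero, and the module $\sigma_a(\fp)R$ has class $1+x_a$. The localization sequence for the $\mathbb G_m$-equivariant $K$-theory of the plane minus the origin gives
$$K_0(\cX)=K_0(R)[t]/\bigl((1-t^4)(1-t^6)\bigr),\qquad t=[\omega].$$
The Euler characteristic $\chi\colon K_0(\cX)\to K_0(R)$ is $K_0(R)$-linear. For $n\ge0$ we have $\chi(t^n)=d_n$, the dimension of the space of modular forms of level one and weight $n$.

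Let $r$ be an odd prime not dividing $m$. A coherent sheaf $\cF$ on $\cX$ with an action of $\mu_m$ has a grading $\cF=\bigoplus_{b\in\Z/m\Z}\cF_b$, where $\zeta_m$ acts on $\cF_b$ by $\zeta_m^b$. For an $m$th root of unity $z\in\bar\F_r$, put
$$\cF(z)=\sum_b[\cF_b]\,z^b\in K_0(\cX)\otimes\bar\F_r .$$
This defines a ring homomorphism on the equivariant Grothendieck ring. If $z\ne1$, then $1-zt^n$ is a unit for every $n$, because $t^{12}-1$ is nilpotent and $z^{12}\ne1$.

\subsection{Two lemmas}

\begin{lemma}\label{fixed}
If $z\ne1$, then
$$\cO_{\bar H}(z)=1-\sum_{a\in(\Z/m\Z)^\times}x_a\,\frac{z^at}{1-z^at}.$$
\end{lemma}

\begin{proof}
For an equivariant bundle $\cN$ write $\lambda(\cN)=\sum_i(-1)^i[\wedge^i\cN]$. Let $g\in\mu_m$ have the same order as $z$. Since $g-1$ is invertible in $A$, the fixed subscheme of $g$ in $\bar H$ is the zero section. In other words, the ideal $J$ of the zero section is generated by the graded pieces of $\cO_{\bar H}$ of degrees $b$ with $z^b\ne1$.

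Choose a surjection onto the sum of these pieces from a sum $\cN$ of powers of $\omega$, each placed in such a degree. Then $\lambda(\cN)(z)$ is a unit. The homology of the Koszul complex of $\cN\otimes\cO_{\bar H}\to\cO_{\bar H}$ is killed by $J$, so it consists of sheaves on the zero section. If $c$ is their alternating sum, then
\begin{equation}\label{koszul}
\lambda(\cN)\,[\cO_{\bar H}]=c .
\end{equation}

We can compute $c$ on the open subscheme $H$. This is the kernel of the equivariant homomorphism
$$E\otimes_\Z\fp\longrightarrow E\otimes_\Z O$$
of smooth group schemes. In suitable bases the homomorphism is $\mathrm{diag}(p,p,1,\dots,1)$, so it is flat. Let $\cN_\fp$ and $\cN_O$ be the conormal bundles of the two zero sections, and let $s$ be the zero section of $E\otimes\fp$. On $E\otimes\fp$, the same Koszul complex gives $\lambda(\cN)[\cO_H]=s_*c$. By flatness, the derived pullback of $[\cO_H]$ along $s$ is $\lambda(\cN_O)$. That of $s_*c$ is $\lambda(\cN_\fp)c$. Hence
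\begin{equation}\label{pullback}
\lambda(\cN)\,\lambda(\cN_O)=\lambda(\cN_\fp)\,c .
\end{equation}

Now $\cN_\fp=\omega\otimes\mathrm{Hom}_\Z(\fp,R)$ is the sum over $a\in(\Z/m\Z)^\times$ of the line bundles $\omega\otimes(\sigma_a(\fp)R)^{-1}$, placed in degree $a$. The same holds with $O$ in place of $\fp$. So \eqref{koszul} and \eqref{pullback} give
$$\cO_{\bar H}(z)=\prod_a\frac{1-z^at}{1-z^at(1-x_a)} .$$
The lemma follows, as all products $x_ax_{a'}$ vanish.
\end{proof}

We can now take a square root.

\begin{lemma}\label{root}
If $z\ne1$, then
$$\cW(z)=1-\frac12\sum_{a\in(\Z/m\Z)^\times}x_a\,\frac{z^at}{1-z^at}.$$
\end{lemma}

\begin{proof}
The group $\mu_m\times\{\pm1\}$ permutes the basis of the cokernel of $\Phi$ freely. So the graded pieces of the cokernel are all isomorphic, and it contributes $0$ at $z$. Thus $\cW(z)^2=\cO_{\bar H}(z)$.

Write $\cW(z)=v+\delta$, where $v\in\bar\F_r[t]/((1-t^4)(1-t^6))$ and $\delta$ lies in the ideal generated by $\Cl(R)$. By Lemma \ref{fixed} we have $v^2=1$, and it is enough to prove that $v=1$. As $r$ is odd, this can be checked modulo each maximal ideal.

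Evaluating the class of a bundle on $\cX_\C$ at a fourth or sixth root of unity gives the trace on its fibre of an automorphism of an elliptic curve. So the values of $v$ are reductions of traces of operators $\gamma g$ on $W$, where $\gamma\in\SL_2(\Z)$ has finite order and $1\ne g\in\mu_m$.

If $\gamma=\pm1$, the trace is the number of fixed points of $\pm g$ on $A$, which is $1$. Otherwise $\gamma$ is conjugate to $\pm T^nS$ with $n\in\{0,1,-1\}$, and by \eqref{law} the trace is
$$-\frac1p\sum_{x\in A}\zeta^{(n\mp(g+\bar g))Q(x)}.$$
The order of $g$ is not $3$, $4$ or $6$, so $g+\bar g\notin\{0,1,-1\}$. Since $Q$ takes each nonzero value $p+1$ times, the sum is $1-(p+1)$, and the trace is again $1$.
\end{proof}

\subsection{The Euler characteristic in weight one}

Let $K$ be a real quadratic subfield of $\Q(\zeta_m)$, and let $\eta$ be its character, viewed modulo $m$. We call a homomorphism $\psi\colon G_K\to\F_r$ \emph{admissible for $m$} if
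\begin{itemize}
\item the nontrivial automorphism of $K$ sends $\psi$ to $-\psi$, and
\item the restriction of $\psi$ to $\Q(\zeta_m)$ is unramified, and is trivial on the decomposition groups at the primes dividing $6m$.
\end{itemize}
By class field theory we view $\psi$ as a function on the ideals of $K$ prime to $m$. It vanishes on the ideals which are stable under $\Gal(K/\Q)$. Composing it with the norm from $\Q(\zeta_{pm})$ gives a homomorphism $\Psi\colon\Cl(R)\to\F_r$, which we extend by zero on $\Z$ to $K_0(R)$.

Let $\epsilon_3$ and $\epsilon_4$ be the nontrivial characters modulo $3$ and $4$. Write $L_{2m}$ for a Dirichlet $L$-function with the Euler factors at the primes dividing $2m$ removed, and put
\begin{equation}\label{Sigma}
\Sigma(m,\eta)=\frac{L_{2m}(-1,\eta)}{12}-\frac{L_{2m}(0,\eta\epsilon_4)}{4}-\frac{L_{2m}(0,\eta\epsilon_3)}{3}.
\end{equation}

\begin{prop}\label{euler}
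The class $\chi(\cW_1\otimes\omega)\in K_0(R)$ has rank zero. The number $\Sigma(m,\eta)$ lies in $\Z[1/m]$, and if $\psi$ is admissible for $m$ then
$$\Psi\bigl(\chi(\cW_1\otimes\omega)\bigr)=-(p-1)\,\Sigma(m,\eta)\,\psi(\fp\cap K)\quad\text{in }\F_r .$$
\end{prop}

\begin{proof}
Sections of $\cW_{\pm1}$ have $h_0=0$, and $\langle n\rangle+\langle-n\rangle=1$ for $n\ne0$. So over $\C$ the pairing $\Phi_{0,0}\colon\cW_1\otimes\cW_{-1}\to\cO(-\infty)$ is perfect. By Serre duality, $\chi(\cW_1\otimes\omega)$ and $\chi(\cW_{-1}\otimes\omega)$ have opposite ranks. The substitution $x\mapsto\bar x$ shows that $\cW_1\cong\cW_{-1}$, so the rank is zero.

Put
$$f(z)=\sum_{n\ge1}d_{n+1}z^n=\frac1z\left(\frac1{(1-z^4)(1-z^6)}-1\right).$$
Expanding in powers of $z$ shows that $\chi\bigl(zt^2/(1-zt)\bigr)=f(z)$. This is an identity of rational functions with denominator $(1-z^4)(1-z^6)$, so it holds at our roots of unity $z\ne1$. Since $\chi(t)=0$, Lemma \ref{root} gives
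$$\chi(\cW(z)\,t)=-\frac12\sum_ax_af(z^a)\qquad(z\ne1).$$
The prime $p$ splits in $K$ and has residue degree $2$ in $\Q(\zeta_m)$, so
$$\Psi(x_a)=2(p-1)\,\eta(a)\,\psi(\fp\cap K).$$
For $z=1$, the class $\chi(\cW\otimes\omega)$ comes from $K_0(R_0)$. It is killed by $\Psi$, because the norm to $K$ of an ideal extended from $\Z[\zeta]$ is generated by a rational number.

We have $[\cW_1]=m^{-1}\sum_zz^{-1}\cW(z)$. After replacing $z^a$ by $z$ and $a$ by $a^{-1}$, we obtain the asserted formula, with $\Sigma(m,\eta)$ replaced by the reduction of
$$\Sigma'=\frac1m\sum_{a\in(\Z/m\Z)^\times}\eta(a)\sum_{z^m=1,\ z\ne1}z^{-a}f(z).$$
Here $z$ runs over complex roots of unity. The number $\Sigma'$ lies in $\Z[1/m,\zeta_m]$ and is Galois invariant, so it lies in $\Z[1/m]$.

It remains to evaluate $\Sigma'$. Replace $f(z)$ by $f(yz)$ with $0<y<1$. We may then include the term $z=1$, since $\sum_a\eta(a)=0$. This gives
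$$\Sigma'=\lim_{y\to1}\sum_{(n,m)=1}\eta(n)\,d_{n+1}\,y^n .$$
Now $d_{n+1}=0$ for even $n$, while for odd $n$
$$d_{n+1}=\frac{n+6}{12}-\frac{\epsilon_4(n)}4-\frac{\epsilon_3(n)}3 .$$
For a nonprincipal Dirichlet character $\xi$, the Abel sum of $\sum\xi(n)n^j$ is $L(-j,\xi)$. As $\eta$ is even, $L(0,\eta)=0$. Therefore $\Sigma'=\Sigma(m,\eta)$.
\end{proof}

\section{From sections to Galois representations}\label{reps}

Let $k$ be an algebraic closure of the residue field of a maximal ideal of $R$. Its characteristic $\ell$ does not divide $6m$. Write $D_p\supset I_p$ for a decomposition group at $p$ and its inertia subgroup.

\begin{prop}\label{galois}
Suppose that $H^0(\cX_k,\cW_1\otimes\omega)\ne0$. Then there is a continuous representation $\rho\colon G_\Q\to\GL_2(k)$ such that:
\begin{enumerate}
\item $\rho$ is unramified at every finite prime other than $p$;
\item $\rho|_{D_p}$ is tamely ramified and irreducible;
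\item the image of $I_p$ in $\PGL_2(k)$ has order divisible by $m$.
\end{enumerate}
\end{prop}

We use the following known results on the Galois representation attached to a cuspidal eigenform $g$.
\begin{itemize}
\item[(a)] If $g$ is a Katz form of weight one over $\bar\F_\ell$, of level prime to $\ell$, then its semisimple representation is unramified at $\ell$ (Gross \cite{Gr1} and Coleman--Voloch \cite{CV}; see \cite[Corollary 1.3]{W2}).
\item[(b)] Suppose that $g$ is a classical form of weight at least two, and that the restriction to $\GL_2(\Z_p)$ of its local component at $p$ contains the cuspidal representation of $\GL_2(\F_p)$ attached to $\Theta$. Then for $\ell\ne p$, the group $I_p$ acts in its $\ell$-adic representation through the tame quotient $A^\times$, by $\Theta\oplus\Theta^p$ or its dual according to the normalization (Carayol \cite{Car}; see \cite{BH} for the local correspondence).
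\item[(c)] If $g$ is a form over $\bar\F_p$ of level one and weight $j+1$, with $1\le j\le p$ and $a_p(g)=0$, then $I_p$ acts by $\omega_2^j\oplus\omega_2^{pj}$, where $\omega_2$ is a fundamental character of level two (Fontaine; see \cite[Theorem 2.6]{Ed}).
\end{itemize}

For $w\gg0$ we have $H^0(\cX_k,\cW\otimes\omega^w)=M_w\otimes k$. So by Lemma \ref{bundle}, a nonzero section $h$ of $\cW_1\otimes\omega$ over $k$ has a nonzero expansion $(h_x)$. Here $h_x\in q^{\langle Q(x)\rangle}k[[q]]$ and $h_0=0$.

\subsection{The case $\ell\ne p$}

By the $q$-expansion principle, $h\mapsto h_x$ defines a map from $\cW$ to the direct image of $\cO_{X(p)}$ over $R[1/p]$. Thus each $h_x$ is a Katz form of weight one on $\Gamma(p)$ over $k$. It is cuspidal, since its translates are combinations of the $h_y$ with $y\ne0$. Choose $x$ with $h_x\ne0$. Then $F=h_x(q^p)$ is a nonzero Katz cusp form of weight one on $\Gamma_1(p^2)$.

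The module generated by $F$ under the Hecke operators away from $p\ell$ contains an eigenvector. Let $\rho$ be the semisimple representation attached to its eigenvalues. By (a), it satisfies (1).

The product of $h$ with a high power of the Hasse invariant lifts to a section $\tilde h$ of $\cW_1\otimes\omega^w$ in characteristic zero. The integral Hecke module generated by $\tilde F(\tau)=\tilde h_x(p\tau)$ maps onto the one generated by $F$. So $\rho$ is the semisimplified reduction of the representation attached to an eigenform $g$ occurring in $\tilde F$.

The translates of $\tilde h_x$ under $\SL_2(\F_p)$ span a sum of representations $W_\theta$ with $\theta$ faithful on $\mu_m$. Each $W_\theta$ is stable under conjugation by $\GL_2(\F_p)$. Hence every irreducible constituent of the automorphic representation generated by $\tilde h_x$ contains at $p$ a cuspidal representation of $\GL_2(\F_p)$, attached to some $\Theta$ which is faithful on $\mu_m$. The form $\tilde F$ lies in this automorphic representation, so (b) applies to $g$.

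The character $\Theta^{p-1}$ has the same order as $\Theta|_C$. This order is divisible by $m$, and it remains so after reduction because $\ell\nmid m$. This proves (3). The two characters of $I_p$ in $\rho$ are therefore distinct, and Frobenius interchanges them, which proves (2).

\subsection{The case $\ell=p$}

The group $C$ has order prime to $p$, so we may assume that $h$ is an eigenvector for $C$. After choosing an embedding $A\subset k$, we have $h_{cx}=c^jh_x$ for $c\in C$, where $j$ is defined modulo $p+1$ and is prime to $m$. In particular $2j\not\equiv0\pmod{p+1}$. Changing the embedding replaces $j$ by $-j$, so we may assume that
$$1\le j\le (p-1)/2 .$$
Put
$$F=\sum_{x\in A}\bar x^{\,j}\,h_x(q^p)\in qk[[q]].$$
The $p+1$ terms in each nonzero $C$-orbit are equal, and the exponents in the term indexed by $x$ are congruent to $Q(x)$ modulo $p$. So $F\ne0$, and no exponent in $F$ is divisible by $p$.

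\begin{lemma}\label{weight}
The series $F$ is the $q$-expansion of a cusp form over $k$ of level one and weight $j+1$.
\end{lemma}

\begin{proof}
We first treat $F^2$. Let $\mathrm{Fr}\colon\cY_k\to\cY_k$ be the $k$-morphism classifying the Frobenius twist $E^{(p)}$. We have $\mathrm{Fr}^*\omega=\omega^p$, and $\mathrm{Fr}$ acts on expansions by $q\mapsto q^p$. Let $V\colon E^{(p)}\to E$ be the Verschiebung, and put
$$Z=\ker(V)\otimes_{\F_p} A\subset\mathrm{Fr}^*H .$$
Pull back $\Phi(h\otimes h)$ by $\mathrm{Fr}$ and restrict it to $Z$. This gives a section $\varphi$ of $\cO_Z\otimes\omega^{2p}$. On the Tate curve, $Z$ is the constant group of points $q\otimes a$, and \eqref{Phi} gives
$$\varphi(a)=\sum_{x-y=a}h_x(q^p)\,h_{\iota y}(q^p).$$

The group scheme $\ker(V)$ is Cartier dual to the Frobenius kernel of $E$. Its coordinate ring is therefore the restricted enveloping algebra of $\mathrm{Lie}(E)=\omega^{-1}$ (see \cite[\S\S14--15]{Mum}). A local generator $\partial$ of $\mathrm{Lie}(E)$ is an additive coordinate on $\ker(V)$, subject to the single relation $\partial^p=\mathrm{Ha}\cdot\partial$, where $\mathrm{Ha}$ is the Hasse invariant. On the Tate curve, the standard generator sends $q^n$ to $\pm n$.

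The two embeddings of $A$ in $k$ then give additive coordinates $X,\bar X$ on $Z$, with $X^p=\mathrm{Ha}\cdot\bar X$ and $\bar X^p=\mathrm{Ha}\cdot X$. The monomials $X^\alpha\bar X^\beta$ with $0\le\alpha,\beta\le p-1$ form a basis of $\cO_Z$, so that $\cO_Z=\bigoplus\omega^{-\alpha-\beta}$. It follows that
$$\varphi(a)=\sum_{0\le\alpha,\beta\le p-1}G_{\alpha,\beta}\;a^\alpha\bar a^\beta,$$
where $G_{\alpha,\beta}$ is the expansion of a section of $\omega^{2p-\alpha-\beta}$ over $\cY_k$.

We compute $\sum_a\bar a^{2j}\varphi(a)$ from both formulas. For $n>0$, the sum $\sum_{a\in A}a^n$ is $-1$ if $p^2-1$ divides $n$, and is $0$ otherwise. So the second formula gives $-G_{p-1,\,p-1-2j}$, which has weight $2j+2$. In the first formula, expand $(\bar x-\bar y)^{2j}$. The sum $\sum_x\bar x^{\,i}h_x$ vanishes unless $i\equiv j\pmod{p+1}$, so only the middle term survives. We get
$$(-1)^j\binom{2j}{j}\,\bar\iota^{\,-j}\,F^2=-G_{p-1,\,p-1-2j}.$$
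Since $2j<p$, the constant on the left is nonzero. Thus $F^2$ is a cusp form of level one and weight $2j+2$.

Let $\widetilde M\subset k[[q]]$ be the ring spanned by the expansions of level one forms of all weights. It is isomorphic to $k[E_4,E_6]/(\mathrm{Ha}-1)$, and is an integrally closed domain graded by $\Z/(p-1)\Z$. The filtration $w(G)$ of a homogeneous element, the least weight in which it occurs, satisfies $w(G^2)=2w(G)$. For these facts see \cite{Se1} and \cite[\S\S1--2]{Se2}. The ring $\widetilde M$ also contains the reduction of every form on $\Gamma_0(p^2)\cap\Gamma_1(p)$ with $p$-integral expansion. Indeed, such a form is a $p$-adic modular function in the sense of Katz, and its reduction is invariant under $1+p\Z_p$ (see \cite{Katz} and \cite[Chapter I]{Gou}).

For large $n$ we have $\Delta^nh\in M\otimes k$. So $\Delta^{pn}F$ is a linear combination of reductions of the kind just described. Thus $F$ lies in the fraction field of $\widetilde M$, and since $F^2\in\widetilde M$ it lies in $\widetilde M$. The group $\F_p^\times$, acting through the grading, multiplies $F^2$ by scalars. It therefore does the same to $F$, so $F$ is homogeneous.

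Finally, $2j+2\le p+1$, and there are no nonzero cusp forms of weight at most $2$. Hence $w(F^2)=2j+2$, and $w(F)=j+1$.
\end{proof}

By the lemma, the kernel of $U_p$ on cusp forms of level one and weight $j+1$ over $k$ is nonzero. It is stable under the Hecke operators, so it contains an eigenform $g$ with $a_p(g)=0$. The representation $\rho$ attached to $g$ satisfies (1). By (c) it is tame at $p$, and the projective image of $I_p$ has order $(p+1)/\gcd(j,p+1)$. This is divisible by $m$, so (3) holds, and (2) follows as before. This completes the proof of Proposition \ref{galois}. \qed

\subsection{The image}

\begin{lemma}\label{image}
If $\rho$ satisfies \textup{(1)--(3)} of Proposition \ref{galois}, its projective image is conjugate to $\PSL_2(\F)$ or $\PGL_2(\F)$, where $\F\subset k$ is a finite field with $|\F|\ge m-1$.
\end{lemma}

\begin{proof}
The projective image $G$ is irreducible, and it contains an element of order $m>5$. By Dickson's classification, it is either dihedral or of the stated form. Suppose that it is dihedral. The image of $I_p$ is cyclic of order greater than $2$, so it lies in the cyclic subgroup of index two. The corresponding quadratic field is then unramified at every finite prime, which is impossible.

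An element of $\PGL_2(\F)$ of order prime to $\ell$ has order dividing $|\F|-1$ or $|\F|+1$. This gives the bound on $|\F|$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Reduction to the existence of admissible characters}

\begin{theorem}\label{criterion}
Let $m>5$ be prime to $6$, and let $K\subset\Q(\zeta_m)$ be a real quadratic field with character $\eta$. Let $r\nmid m$ be an odd prime with $\Sigma(m,\eta)\not\equiv0\pmod r$, and let $\psi\colon G_K\to\F_r$ be admissible for $m$. Suppose that $p$ is a prime such that
\begin{itemize}
\item $p\equiv-1\pmod m$ and $p\not\equiv1\pmod r$, and
\item $\psi$ is nonzero on the primes of $K$ above $p$.
\end{itemize}
Then there is a tame $p$-field with group $\PSL_2(\F)$ or $\PGL_2(\F)$, where $|\F|\ge m-1$, in which the ramification index of $p$ is divisible by $m$.
\end{theorem}

\begin{proof}
By Proposition \ref{euler}, the perfect complex $R\Gamma(\cX,\cW_1\otimes\omega)$ has nonzero class in $K_0(R)$. It is therefore not acyclic, and $\cW_1\otimes\omega$ has nonzero cohomology on some closed fibre $\cX_k$. The class has rank zero, so $H^0$ and $H^1$ have the same dimension on this fibre. Hence $H^0\ne0$. Now apply Proposition \ref{galois} and Lemma \ref{image}, and take the field cut out by the projectivization of $\rho$.
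\end{proof}

\subsection{Construction of admissible characters}

We take $\psi$ to be a ring class character whose ramification is absorbed by the cyclotomic field, as in Abhyankar's lemma. This makes the first term of \eqref{Sigma} vanish modulo $r$. The nonvanishing will come from the second term.

Let $D\equiv1\pmod4$ be a prime, and let $K=\Q(\sqrt D)$. Write $h_K$ for its class number and $h(-4D)$ for that of $\Q(\sqrt{-D})$.

\begin{lemma}\label{characters}
Let $r>3$ be a prime not dividing $D\,h_K\,h(-4D)$. Let $p_1\equiv1\pmod{4r}$ be a prime with $\eta(p_1)=-1$. Then there is a set of primes $p_2\nmid 6rDp_1$, of positive density, for which $m=Dp_1p_2$ has the following properties:
\begin{enumerate}
\item $\Sigma(m,\eta)\not\equiv0\pmod r$.
\item The prime $p_2$ splits in $K$, and there is a character $\psi$, admissible for $m$, which is ramified exactly at the two primes above $p_2$.
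\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=\cO_K[1/6]^\times$ and $K_1=K(\mu_r,U^{1/r})$. We take the primes $p_2$ such that
\begin{itemize}
\item $p_2$ splits completely in $K_1$,
\item $p_2\equiv7\pmod{12}$, and
\item $p_2$ is not an $r$th power modulo $p_1$.
\end{itemize}
The group $\Gal(K(\mu_r)/K)$ acts on $\Gal(K_1/K(\mu_r))$ by the cyclotomic character, which is nontrivial. So the largest subfield of $K_1$ which is abelian over $\Q$ is $K(\mu_r)$. This field is unramified at $2$, $3$ and $p_1$. Hence $K_1$ is linearly disjoint from $\Q(\mu_{12p_1})$, and our primes have positive density by the Chebotarev theorem.

We have $\eta(p_2)=\epsilon_3(p_2)=1$ and $p_2\equiv1\pmod r$. The first term of \eqref{Sigma} contains the factor $1-\eta(p_2)p_2$, and $L(-1,\eta)\in\Z[1/6D]$, so this term vanishes modulo $r$. The third term contains the factor $1-\eta\epsilon_3(p_2)=0$. Finally $\eta\epsilon_4(p_1)=\eta\epsilon_4(p_2)=-1$, so $L_{2m}(0,\eta\epsilon_4)=4h(-4D)$. Therefore
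$$\Sigma(m,\eta)\equiv-h(-4D)\not\equiv0\pmod r .$$

Let $\fq$ be a prime of $K$ above $p_2$, and choose a surjection $\nu\colon(\cO_K/\fq)^\times\to\F_r$. It vanishes on $U$. For an ideal $\fa$ prime to $p_2$, write $\fa^{h_K}=(\alpha)$ and put
$$\psi(\fa)=\nu(\alpha/\alpha'),$$
where $\alpha'$ is the conjugate of $\alpha$. This is a well defined ray class character modulo $p_2$, and conjugation sends it to $-\psi$. Since $r\nmid h_K$, it is ramified at both primes above $p_2$.

The character $\psi$ vanishes on the primes above $2$ and $3$, because there $\alpha\in U$. It vanishes on the primes above $D$ and $p_1$, because they are stable under conjugation. At the primes above $p_2$, the completion of $K$ is $\Q_{p_2}$. The maximal abelian extension of exponent $r$ of $\Q_{p_2}$ has degree $r^2$. It is contained in $\Q_{p_2}(\mu_{p_1p_2})$, since $r$ divides both $p_2-1$ and the order of $p_2$ modulo $p_1$. So the restriction of $\psi$ to $\Q(\zeta_m)$ is trivial on the decomposition groups above $p_2$ as well, and $\psi$ is admissible.
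\end{proof}

\subsection{The density argument}

Let $\mathcal E$ be the set of primes for which the conclusion of Theorem \ref{main} fails. Fix $D>N$, $r$ and $p_1$ as in Lemma \ref{characters}.

For each prime $p_2$ given by the lemma, let $L(p_2)$ be the compositum of $K(\mu_{p_2})$ and the field cut out by $\psi$. Then
$$\Gal(L(p_2)/K)=(\Z/p_2\Z)^\times\times\F_r .$$
The inertia groups at the two primes above $p_2$ are the graphs of two opposite surjections $(\Z/p_2\Z)^\times\to\F_r$. As $r$ is odd, they generate the whole group. No other finite prime of $K$ ramifies in $L(p_2)$. So the fields $L(p_2)$, together with $\Q(\mu_{rDp_1})$, are linearly disjoint over $K$.

Consider the primes $p$ with
\begin{equation}\label{progression}
p\equiv-1\pmod{Dp_1},\qquad p\not\equiv1\pmod r .
\end{equation}
They split in $K$. By Theorem \ref{criterion}, such a prime is not in $\mathcal E$ if, for some $p_2$, a prime of $K$ above it has Frobenius $(-1,c)$ in $L(p_2)$ with $c\ne0$. Hence, for any finite set of primes $p_2$, the upper relative density of $\mathcal E$ among the primes \eqref{progression} is at most
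$$\prod_{p_2}\left(1-\frac{1-1/r}{p_2-1}\right).$$
Since $\sum1/p_2$ diverges, the primes of $\mathcal E$ which satisfy \eqref{progression} have density zero.

Now keep $D$ and $r$ fixed and vary $p_1$. The sum $\sum1/p_1$ diverges, so almost every prime $p$ is congruent to $-1$ modulo some $p_1$, and finitely many $p_1$ suffice to leave out a set of arbitrarily small density. It follows that the primes of $\mathcal E$ which are congruent to $-1$ modulo $D$ have upper density at most $1/(r-1)$. As $r$ can be taken arbitrarily large, they have density zero.

Finally, $\sum1/D$ diverges over the primes $D\equiv1\pmod4$ with $D>N$. The same argument then shows that $\mathcal E$ has density zero. This proves Theorem \ref{main}. \qed

\medskip
\noindent{\bf Remarks:}
\begin{itemize}
\item The representation $\rho$ comes either from a weight one form in characteristic $\ell\ne p$ which does not lift to characteristic zero, or from a non-dihedral supersingular form of level one modulo $p$. The argument does not say which. It gives no control over $\ell$, and it does not distinguish $\PSL_2(\F)$ from $\PGL_2(\F)$.
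\item The representation $\rho$ is odd and $\ell\ne2$, so our fields are totally complex.
\item We need $p+1$ to have a suitable divisor $m$. Whether nonsolvable tame $p$-fields exist for all sufficiently large $p$ remains open.
\end{itemize}

\section{An explicit family}\label{example}

When the class number of $K$ has an odd prime factor, one can sometimes take $\psi$ to be unramified and dispense with $p_1$ and $p_2$.

\begin{cor}
Let $p\equiv-1\pmod{687}$ be a prime such that the primes of $\Q(\sqrt{229})$ above $p$ are not principal. Then there is a tame $p$-field with group $\PSL_2(\F)$ or $\PGL_2(\F)$, where $|\F|\ge228$, in which the ramification index of $p$ is divisible by $229$.
\end{cor}

\begin{proof}
Take $m=229$, $K=\Q(\sqrt{229})$ and $r=3$, and note that $687=3\cdot229$. The class number of $K$ is $3$. Let $\psi$ be a nontrivial character of its class group. The primes of $K$ above $2$ and $229$ are principal. Since $3$ is not a cube modulo $229$, the primes above $3$ have residue degree divisible by $3$ in $\Q(\zeta_{229})/K$. So $\psi$ is admissible.

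We have $L(-1,\eta)=-162$, $h(-916)=10$ and $\eta(2)=-1$. The Euler factor at $2$ multiplies the first term of \eqref{Sigma} by $3$ and kills the third. Thus
$$\Sigma(229,\eta)=-\frac{3\cdot162}{12}-\frac{10}4=-43,$$
which is prime to $3$, and Theorem \ref{criterion} applies.
\end{proof}

The smallest such prime is $p=1373$.

\end{document}
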